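\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{defn}{Definition}[section]
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{theo}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{remark}[defn]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\saw}[1]{(\!(#1)\!)}

\begin{document}

\title{Rho invariants and minimal crystallizations of 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\hrule
\begin{abstract}
We bound the number of vertices of a crystallization of a closed oriented 3-manifold from below by a fourth
difference of its Atiyah--Patodi--Singer rho invariants. A third difference bounds the number of tetrahedra of an
arbitrary triangulation. It follows that, for every $p\geq 4$, a minimal crystallization of $L(p,1)$ has $4p$
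vertices and a minimal triangulation has $p-3$ tetrahedra. We determine both minima for further families of lens
spaces with arbitrarily long continued fractions. We also prove that the values conjectured by Casali and
Cristofori, and by Matveev, Jaco and Rubinstein, are asymptotically correct for almost all lens spaces.
\end{abstract}

\noindent {\small {\em MSC 2020\,:} Primary 57Q15. Secondary 57K31, 58J28, 05C15.}
\medskip
\hrule

\section{Introduction and Results}

A {\em pseudotriangulation} of a closed connected 3-manifold $M$ is a regular cell decomposition of $M$ whose
closed cells are simplices. It is {\em contracted} if it has only four vertices. The dual graph, with its natural
edge coloring, is then a {\em crystallization} of $M$, and its vertices correspond to the facets. Pezzana \cite{pe}
proved that crystallizations always exist. Let $\Psi(M)$ be the least number of vertices in a crystallization of
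$M$. Let $c(M)$ be the least number of tetrahedra in a {\em triangulation} of $M$, by which we mean any way of
obtaining $M$ from tetrahedra by gluing their faces in pairs.

Basak and Datta \cite{bd} defined a weight $\psi(M)$ from presentations of $\pi_1(M)$ and proved the following.

\begin{prop}[Basak--Datta]\label{prop:bd}
For every closed connected $3$-manifold, $\Psi(M)\geq\psi(M)\geq 6\beta_1(M)+2$.
\end{prop}

They showed that the first inequality is sharp for seven manifolds. To see how far it can be from sharp, let
$0<q<p$ be coprime. Write $p/q=[a_1,\dots,a_n]$ as a regular continued fraction with $a_n\geq2$, and put
$S(p,q)=a_1+\dots+a_n$. For $p\geq4$ it is known that
\begin{equation}\label{eq:upper}
\Psi(L(p,q))\leq 4S(p,q),\qquad c(L(p,q))\leq S(p,q)-3 .
\end{equation}
The first bound is due to Casali and Cristofori \cite{cc} and, for $L(kq\pm1,q)$, to Basak and Datta \cite{bd}.
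Equality is conjectured in \cite{cc}. The second bound, and the conjecture that it is an equality, are due to
Matveev \cite{ma} and to Jaco and Rubinstein \cite{jr06}. Since $\psi(L(p,q))$ does not depend on $q$, it follows from
\eqref{eq:upper} and \cite{abh} that $\psi(L(p,1))=O(\log p\log\log p)$, while the conjectured value of
$\Psi(L(p,1))$ is $4p$.

Swartz \cite{sw} proved the first conjecture for $L(kq+1,q)$ with $k$ and $q$ odd. The second is known for
$L(2k,1)$ and some other families of even order, by work of Jaco, Rubinstein, Spreer and Tillmann
\cite{jrt09,jrt11,jrst}. Hobkirk and Spreer \cite{hs} recently proved it for $L(3k,1)$. These proofs use surfaces
dual to $\Z_2$- or $\Z_3$-cohomology classes. For all lens spaces, Lackenby and Purcell \cite{lp} showed that
$c(L(p,q))$ is at least a universal constant times $S(p,q)$. Cha \cite{cha} introduced rho invariants as lower
bounds for complexity. His bound, improved by Lim \cite{lim}, is linear in $p$ for $L(p,1)$, with a small slope.

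Here we show that suitable {\em differences} of rho invariants give sharp bounds. Let $M$ be oriented. A
{\em character} is a homomorphism $\chi\colon H_1(M;\Z)\to U(1)$. Let $L_\chi$ be the associated flat line bundle and
$\rho(\chi)$ its rho invariant (Subsection \ref{sub:rho}).

\begin{defn}
{\rm Put $h(\chi)=1+\dim H^1(M;L_\chi)-\dim H^0(M;L_\chi)$. For characters $\chi,\alpha_1,\dots,\alpha_k$ and
$A\subseteq\{1,\dots,k\}$, put
$$
\chi_A=\chi\prod_{l\in A}\alpha_l,\qquad
\Delta_k=\Delta(\chi;\alpha_1,\dots,\alpha_k)=\sum_A(-1)^{|A|}\rho(\chi_A).
$$}
\end{defn}

\begin{theo}\label{T1}
Let $M$ be a closed connected oriented $3$-manifold with a crystallization on $m$ vertices. For all characters
$\chi,\alpha_1,\dots,\alpha_4$,
\begin{equation}\label{eq:main}
m\ \geq\ 2+|\Delta_4|+\sum_{|A|\geq2}h(\chi_A)-\sum_{|A|\leq1}h(\chi_A).
\end{equation}
Consequently, $m\geq 2+|\Delta_4|+\frac38\sum_A h(\chi_A)$.
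\end{theo}

When all the characters are trivial, this is the bound $6\beta_1(M)+2$ of Proposition \ref{prop:bd}. The next
result applies to all triangulations, and so to all pseudotriangulations.

\begin{theo}\label{T2}
Let $M$ be a closed connected oriented $3$-manifold with a triangulation by $t$ tetrahedra. For all characters
$\chi,\alpha_1,\alpha_2,\alpha_3$, we have $t\geq\frac12|\Delta_3|-1$.
\end{theo}

From these theorems and a refinement of their proofs we obtain exact values.

\begin{theo}\label{T3}
Both inequalities in \eqref{eq:upper} are equalities in the following cases.
\begin{enumerate}[{\rm (i)}]
\item $q=1$ and $p\geq4$. Thus $\Psi(L(p,1))=4p$ and $c(L(p,1))=p-3$.
\item $n\geq2$, the numbers $a_2,\dots,a_{n-1}$ are even, and $a_1,a_n$ are at least $3$ and not both odd.
\end{enumerate}
\end{theo}

\begin{cor}\label{C1}
$\Psi(L(kq+1,q))=4(k+q)$ for all $k,q\geq3$. Hence the crystallizations of these spaces constructed in
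\cite{bd,cc} are minimal, whatever the parities of $k$ and $q$.
\end{cor}

For a general lens space, the possible error in the two conjectures is controlled by the length of the continued
fraction alone.

\begin{theo}\label{T4}
For $p\geq4$ and $p/q=[a_1,\dots,a_n]$,
$$
\Psi(L(p,q))\geq4\big(S(p,q)-16n-4\big),\qquad c(L(p,q))\geq S(p,q)-16n-5 .
$$
\end{theo}

\begin{cor}\label{C2}
As $p\to\infty$, for all but a proportion $O(1/\log\log p)$ of the $q$ coprime to $p$, both
$\Psi(L(p,q))/4S(p,q)$ and $c(L(p,q))/S(p,q)$ equal $1-O(1/\log\log p)$.
\end{cor}

The proofs glue copies of $M\times[0,1]$ into a 4-manifold by the reflection construction of Davis \cite{da}. Its
twisted signature is a difference of rho invariants, and the size of the triangulation bounds the rank of its
intersection form. For a crystallization the Euler characteristic is $m-16$, which is the analogue of the
Charney--Davis quantity \cite{cd}. Swartz \cite{sw} met the same quantity as an average Euler characteristic of
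dual surfaces, and pointed out this connection.

\begin{remark}
{\rm We do not prove either conjecture in full. Theorem \ref{T4} gives nothing when the partial quotients are small
on average. Nor do we claim that \eqref{eq:main} is at least $\psi(M)$ for every $M$; the two bounds can be used
together.}
\end{remark}

\section{Preliminaries}

\subsection{Rho Invariants}\label{sub:rho}

Let $N$ be a closed oriented 3-manifold with a flat unitary line bundle $\LL$. The rho invariant $\rho(N,\LL)\in\R$
of Atiyah, Patodi and Singer is additive over components, changes sign with the orientation, and vanishes if $\LL$
is trivial. We use the following property \cite[Theorem 2.4]{aps}.

\begin{prop}[Atiyah--Patodi--Singer]\label{prop:aps}
If $W$ is a compact oriented $4$-manifold with a flat unitary line bundle $\LL$, then
$\rho(\partial W,\LL)=\sigma(W)-\sigma(W,\LL)$. Here $\sigma(W,\LL)$ is the signature of the Hermitian intersection
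form on $H_2(W;\LL)$.
\end{prop}

Let $r(W,\LL)$ be the rank of this form, so that $|\sigma(W,\LL)|\leq r(W,\LL)$. It is the rank of the map
$H^2(W,\partial W;\LL)\to H^2(W;\LL)$. Write $b_i$ for Betti numbers with coefficients in $\LL$, and $e$ for the Euler
characteristic. If $W$ is connected with nonempty boundary, the exact sequence of the pair and duality give
\begin{equation}\label{eq:rank}
r(W,\LL)=e(W)+2\big(b_1(W)-b_0(W)\big)-\big(b_1(\partial W)-b_0(\partial W)\big).
\end{equation}

The next statements are in \cite[Sections 2.2 and 3]{to}. The second is a consequence of Wall's non-additivity
theorem.

\begin{prop}\label{prop:cut}
\begin{enumerate}[{\rm (i)}]
\item If $\Sigma$ is a closed oriented surface, then $\rho(\Sigma\times S^1,\LL)=0$ for every $\LL$.
\item Let $Y_0,Y_1,Y_2$ be compact oriented $3$-manifolds with $\partial Y_1=-\partial Y_0=-\partial Y_2=F$, carrying
flat unitary line bundles identified over $F$. Then
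$$\rho(Y_1\cup Y_2)=\rho(Y_1\cup Y_0)+\rho(-Y_0\cup Y_2)+\tau_\LL-\tau_\C .$$
Here $\tau_\LL$ and $\tau_\C$ are the Maslov indices of the three kernels of $H_1(F)\to H_1(Y_i)$, with twisted and
with constant coefficients.
\end{enumerate}
\end{prop}

The Maslov index is an invariant of three Lagrangians in a skew-Hermitian space. It changes sign when the form is
negated.

\subsection{Lens Spaces}\label{sub:lens}

For $\chi\neq1$, all homology of $L(p,q)$ with coefficients in $L_\chi$ vanishes. So $h(\chi)=1$ for $\chi\ne1$, while
$h(1)=0$. Let $\chi^{(j)}$ send the standard generator to $e^{2\pi ij/p}$. With a suitable orientation
\cite[Section 2.4]{to},
\begin{equation}\label{eq:lp1}
\rho\big(L(p,1),\chi^{(j)}\big)=\frac{2j(p-j)}{p}-1\qquad(0<j<p).
\end{equation}

For general $q$, put $q_0=p$, $q_1=q$ and $q_{i-1}=a_iq_i+q_{i+1}$, so that $q_n=1$ and $q_{n+1}=0$. Define
$D\colon\R^n\to\R^n$ by
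$$(Dx)_i=a_ix_i+x_{i-1}-x_{i+1},\qquad x_0=x_{n+1}=0 .$$
Let $U=\{u\in\R^n:Du\in\Z^n\}/\Z^n$. If $u_0=0$ and $u_{i+1}=u_{i-1}+a_iu_i$, then $q_iu_{i-1}+q_{i-1}u_i=pu_1$ for all
$i$. In particular $u_{n+1}=pu_1$. Hence $u\mapsto pu_1$ is an isomorphism $U\to\Z_p$, and we identify $\chi^{(j)}$
with the element of $U$ having $u_1=j/p$.

Let $\delta$ be the indicator function of $\Z$. Put $\saw{x}=\{x\}-\frac12$ for $x\notin\Z$, and $\saw{x}=0$ for
$x\in\Z$. Put
$$B(x)=\{x\}^2-\{x\},\qquad \kappa(x,y)=4\saw{x}\saw{y}-\delta(x)\delta(y).$$
The following lemma is the classical evaluation of Dedekind sums by the Euclidean algorithm.

\begin{lemma}\label{lem:formula}
With a suitable orientation of $L(p,q)$, there is a constant $C$ such that, for all $u\in U$,
$$\rho(u)=C+\sum_{i=1}^n(-1)^{i-1}\big(2a_iB(u_i)+\kappa(u_{i-1},u_i)\big).$$
\end{lemma}

\begin{proof}
Let $s(a,b;x,y)=\sum_{\mu\bmod b}\saw{a(\mu+y)/b+x}\saw{(\mu+y)/b}$. By \cite[Proposition 2.12]{aps} and the finite
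Fourier expansion of $\saw{\mu/p}$,
$$
\pm\rho(\chi^{(j)})=\frac1p\sum_{\nu=1}^{p-1}\cot\frac{\pi\nu}{p}\cot\frac{\pi\nu q}{p}\,\big(e^{2\pi i\nu j/p}-1\big)
=4s(q,p;j/p,0)-4s(q,p;0,0).
$$
For coprime $a,b>0$, Rademacher's reciprocity law \cite{ra} states that
$$
4s(a,b;x,y)+4s(b,a;y,x)=\kappa(x,y)+\frac{2a}{b}\bar B(y)+\frac{2b}{a}\bar B(x)+\frac{2}{ab}\bar B(ay+bx),
$$
where $\bar B=B+\frac16$. Put $s_i=s(q_i,q_{i-1};u_i,u_{i-1})$. The definition of $s$ gives
$s(q_{i-1},q_i;u_{i-1},u_i)=s_{i+1}$ and $s_{n+1}=0$. Since $q_iu_{i-1}+q_{i-1}u_i\in\Z$,
$$
4s_i+4s_{i+1}=\kappa(u_{i-1},u_i)+\frac{2q_i}{q_{i-1}}B(u_{i-1})+\frac{2q_{i-1}}{q_i}B(u_i)+\mbox{constant}.
$$
Take the alternating sum over $1\leq i\leq n$ and use $q_{i-1}-q_{i+1}=a_iq_i$.
\end{proof}

\subsection{The Reflection Construction}\label{sub:refl}

We use two systems of subsets $F_1,\dots,F_k$ of $M$.
\begin{enumerate}[(a)]
\item Let $X$ be a contracted pseudotriangulation with vertices $v_1,\dots,v_4$. Take $k=4$, and let $F_i$ be the
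3-cell dual to $v_i$. The components of $F_i\cap F_j$ are the discs dual to the edges joining $v_i$ and $v_j$. We
say that these edges have {\em type} $ij$.
\item Let $T$ be a triangulation with $t$ tetrahedra. Glue the tetrahedra along the $t-1$ faces dual to a spanning
tree of the dual graph. This gives a ball $P$ with $t+3$ vertices, all of whose edges lie on $\partial P$. So $M$ has
a handle decomposition with 0-handles at the vertices of $T$, 1-handles along its edges, 2-handles along the
remaining $t+1$ triangles, and one 3-handle. Take $k=2$. Let $F_1$ be the union of the 0-handles and $F_2$ the
3-handle. Then $F_1\cap F_2$ consists of $t+3$ discs, one for each vertex of $P$.
\end{enumerate}
In both cases each $F_i\cup F_j$, $i\ne j$, is connected and carries $\pi_1(M)$. In (a) this holds because its
complement is a handlebody. In (b) it holds because the core of each 1-handle can be pushed into $F_2$.

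Take one copy of $M\times[0,1]$ for each $A\subseteq\{1,\dots,k\}$. For $i\notin A$, glue the copies $A$ and $A\cup\{i\}$
by the identity along $F_i\times\{1\}$. Call the result $W$. Near a point lying in exactly $j$ of the sets
$F_i\times\{1\}$, these sets are the faces of a corner $\R^{4-j}\times[0,\infty)^j$, and $2^j$ such corners are glued
together. So $W$ is a compact connected PL 4-manifold, and hence is smoothable. Orient the copy $A$ with the sign
$(-1)^{|A|}$; this orients $W$. Let $M_A$ be the copy $A$ of $M\times\{0\}$, and put $\partial_0W=\bigsqcup_AM_A$.

The manifold $W$ is obtained from a collar of $\partial_0W$ by attaching handles. For each set $J$ of $j\geq1$
indices, there is one $j$-handle for each component of $\bigcap_{i\in J}F_i$ and each $A$ disjoint from $J$. The core
of a 1-handle is two copies of $\{z\}\times[0,1]$, where $z$ is the center of the ball. The core of the 2-handle of a
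disc $d\subseteq F_i\cap F_j$ is four copies of $\gamma_d\times[0,1]$, where the path $\gamma_d$ joins the centers of
the two adjacent balls through $d$.

Now fix characters $\chi,\alpha_1,\dots,\alpha_k$. Since $F_i$ is a disjoint union of balls, $L_{\alpha_i}$ has a flat
unit section $s_i$ over $F_i$. Put $L_{\chi_A}$ on the copy $A$. Over $F_i\times\{1\}$, glue it to
$L_{\chi_A}\otimes L_{\alpha_i}$ by $\xi\mapsto\xi\otimes s_i$. These maps commute, so they define a flat unitary line
bundle $\LL_\chi$ on $W$. Its restriction to $M_A$ is $L_{\chi_A}$.

We record the boundary of a 2-handle when $F_i$ and $F_j$ are both connected. Direct the paths $\gamma_d$ from
$F_j$ to $F_i$. Fix one disc $d_0$, let $g_d\in H_1(M;\Z)$ be the class of $\gamma_d-\gamma_{d_0}$, and let $\Gamma_{ij}$
be the set of all the $g_d$. This set contains $0$ and generates $H_1(M;\Z)$. So no nontrivial character is constant
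on it.

Trivialize all bundles over $F_j$ and over $F_i$. With a suitable convention for holonomy, the transition across
$d$ for $L_\omega$ is multiplication by $\omega(g_d)$. Hence the boundary of the 2-handle $(d,A)$ has coefficients
\begin{equation}\label{eq:bdry}
1,\qquad\alpha_i^{-1}(g_d),\qquad\chi_A(g_d),\qquad(\chi_A\alpha_j)(g_d)
\end{equation}
on the 1-handles $(F_j,A)$, $(F_j,A\cup\{i\})$, $(F_i,A)$, $(F_i,A\cup\{j\})$, up to nonzero factors independent of $d$.

\section{Proofs of Theorems \ref{T1} and \ref{T2}}

\noindent {\em Proof of Theorem} \ref{T1}. Let $X$ be the contracted pseudotriangulation with $m$ facets, and use
system (a). The $F_i$ cover $M$, so $\partial W=\partial_0W$. Interchanging the copies $A$ and $A\cup\{1\}$ reverses
the orientation of $W$, so $\sigma(W)=0$. By Proposition \ref{prop:aps},
\begin{equation}\label{eq:sig}
|\Delta_4|=|\sigma(W,\LL_\chi)|\leq r(W,\LL_\chi).
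\end{equation}
The complex $X$ has $4$ vertices, $m+4$ edges, $2m$ triangles and $m$ facets. Counting handles gives
$$e(W)=-8\cdot4+4(m+4)-2\cdot2m+m=m-16 .$$
Write $h_A=h(\chi_A)$. Then $b_1(\partial W)-b_0(\partial W)=\sum_Ah_A-16$, and \eqref{eq:rank} becomes
\begin{equation}\label{eq:rW}
r(W,\LL_\chi)=m+2\big(b_1(W)-b_0(W)\big)-\sum_Ah_A .
\end{equation}

\noindent {\em Claim.} $b_1(W)-b_0(W)\leq\sum_{|A|\leq1}h_A-1$.

\smallskip

Give each $M_A$ the cell structure of $X$ and add the cores of the handles. The cores of the 1-handles are $32$
disjoint arcs. Collapsing them leaves a complex with $32$ vertices. So $b_1(W)-b_0(W)=\dim\mathcal Z-32$, where
$\mathcal Z$ is the space of 1-cocycles of the collapsed complex.

An element of $\mathcal Z$ is a family of cocycles $z_A\in Z^1(X;L_{\chi_A})$ satisfying one relation for each
2-handle. For an edge $f$ of type $ij$ and a set $A$ disjoint from $\{i,j\}$, this is a linear relation with nonzero
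coefficients among the values on $f$ of
$$z_A,\quad z_{A\cup\{i\}},\quad z_{A\cup\{j\}},\quad z_{A\cup\{i,j\}} .$$
Filter $\mathcal Z$ by the least size of a set $A$ with $z_A\neq0$. Each $A$ with $|A|\leq1$ contributes at most
$\dim Z^1(X;L_{\chi_A})=h_A+3$ to the dimension.

Suppose that $|A|\geq2$ and that all components indexed by smaller sets vanish. By the relations, $z_A$ vanishes on
all edges of type $ij$ with $i,j\in A$. Let $l\notin A$. The link of $v_l$ is a sphere whose vertices have three
colors. Its subgraph on the colors $i$ and $j$ is connected, being the complement of disjoint open discs. The
cocycle condition on the triangles $v_iv_jv_l$ now shows that, if $z_A$ vanishes on one edge of type $il$, then it
vanishes on all edges of types $il$ and $jl$.

If this happens for each $l\notin A$, then $z_A=0$, because every remaining edge lies in a triangle with $v_i$. Thus
$A$ contributes at most $4-|A|$. Altogether,
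$$\dim\mathcal Z\leq\sum_{|A|\leq1}(h_A+3)+6\cdot2+4\cdot1=\sum_{|A|\leq1}h_A+31 .$$
This proves the claim.

The claim, \eqref{eq:sig} and \eqref{eq:rW} give \eqref{eq:main}. For a set $E\subseteq\{1,\dots,4\}$, replace $\chi$
by $\chi_E$, and $\alpha_l$ by $\alpha_l^{-1}$ for $l\in E$. This permutes the sixteen characters and preserves
$|\Delta_4|$. Each $h_A$ gets a minus sign in five of the sixteen resulting inequalities. Their average is the last
assertion. \hfill$\Box$

\bigskip

In system (b) the boundary of $W$ has a further part. Write $\partial W=\partial_0W\sqcup Z$, where $Z$ is made of
four copies of the 1-handles and 2-handles of $M$.

\begin{lemma}\label{lem:Z}
For fixed $\alpha_1,\alpha_2$, the number $\rho(Z,\LL_\chi)$ does not depend on $\chi$.
\end{lemma}

\begin{proof}
A 1-handle $I\times D^2$ meets $F_1$ in $\partial I\times D^2$ and meets $F_2$ in $I\times(\mbox{arcs})$. So its four
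copies form the product of a circle and a planar surface. The same holds for a 2-handle, with $F_1$ and $F_2$
interchanged. Thus $Z=Z_1\cup_FZ_2$, where $Z_i$ comes from the $i$-handles and is a disjoint union of such products.
The surface $F$ is a union of tori $S^1\times S^1$. The first factor is the circle factor in $Z_1$ and a boundary
circle of the planar surface in $Z_2$. For the second factor these roles are reversed.

Let $\chi'$ be another character. The bundles $L_\chi$ and $L_{\chi'}$ are trivial over each handle of $M$. So
$\LL_\chi$ and $\LL_{\chi'}$ are isomorphic over $Z_1$ and over $Z_2$; they differ only by a scalar in the gluing on each
torus. Apply Proposition \ref{prop:cut}(ii) with $Y_1=Z_1$, $Y_2=(Z_2,\LL_\chi)$ and $Y_0=(Z_2,\LL_{\chi'})$. The
manifold $-Y_0\cup Y_2$ is a union of products $\Sigma\times S^1$ with $\Sigma$ closed. By Proposition
\ref{prop:cut}(i), it remains to show that both Maslov indices vanish.

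With either system of coefficients, only tori with trivial holonomy contribute to $H_1(F)$. Write
$H_1(F)=H'\oplus H''$, where the summands are spanned by the first and by the second factors of these tori. A flat
line bundle on a product is an external tensor product. So, by the K\"unneth formula, each of the three kernels is
the sum of a subspace of $H'$ and a subspace of $H''$. The involution equal to $1$ on $H'$ and $-1$ on $H''$ therefore
preserves the three kernels. It negates the intersection form. Hence each Maslov index equals its own negative.
\end{proof}

\noindent {\em Proof of Theorem} \ref{T2}. We may assume $\alpha_1\neq1$, since otherwise $\Delta_3=0$. Use system
(b). Apply Proposition \ref{prop:aps} to $\LL_\chi$ and to $\LL_{\chi\alpha_3}$, and subtract. The term $\sigma(W)$
cancels, and by Lemma \ref{lem:Z} so does the contribution of $Z$. We get
$$|\Delta_3|=|\sigma(W,\LL_\chi)-\sigma(W,\LL_{\chi\alpha_3})| .$$
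The intersection form vanishes on classes coming from $\partial_0W$. So its rank is at most
$\dim H_2(W,\partial_0W;\LL_\chi)$. There are $t+3$ handles of index $2$ and none of higher index. Let $R(\chi)$ be the
rank of the boundary map from 2-handles to 1-handles, with coefficients in $\LL_\chi$. Then
\begin{equation}\label{eq:R}
|\Delta_3|\leq2(t+3)-R(\chi)-R(\chi\alpha_3).
\end{equation}
Trivialize $L_{\alpha_1}$ over the ball $F_2$. Up to constant factors, the 2-handle of a disc $d$ has coefficients $1$
and $s_1(d)$ on the two 1-handles of $F_2$. If $s_1(d)$ were independent of $d$, then $L_{\alpha_1}$ would be trivial
over $F_1\cup F_2$, and so $\alpha_1=1$. Hence both ranks are at least $2$, and $|\Delta_3|\leq2t+2$. \hfill$\Box$

\section{A refinement for characters of large order}

For Theorem \ref{T3}(ii) we need better additive constants. They come from the linear independence of the
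functions in \eqref{eq:bdry}.

\begin{lemma}\label{lem:indep}
Let $\Gamma\subseteq H_1(M;\Z)$, and suppose that none of $\chi,\chi\alpha,\chi\alpha^2,\chi\alpha^3$ is constant on
$\Gamma$. Suppose that $\alpha$ takes at least four values on $\Gamma$. Consider the two quadruples
$$(1,\alpha^{-1},\chi,\chi\alpha),\qquad(1,\alpha^{-1},\chi\alpha,\chi\alpha^2)$$
of functions on $\Gamma$. Then any three members of one quadruple are linearly independent, and at least one of the
two quadruples is linearly independent.
\end{lemma}

\begin{proof}
Put $x=\alpha$ and $y=\chi\alpha$. After multiplication by $x$, the quadruples are $(x,1,y,xy)$ and $(x,1,xy,x^2y)$.
No ratio of two members of one quadruple is constant, so there is no relation with two terms. Any three members
include two with ratio $x$. Three nonzero complex numbers with given moduli and sum zero are determined up to
rotation and reflection. So a relation with three terms would allow only two values of $x$.

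If both quadruples are dependent, we therefore have
$$c_1+c_2x=y(c_3+c_4x),\qquad c_5+c_6x=xy(c_7+c_8x),$$
with every $c_i\neq0$. Then $x(c_1+c_2x)(c_7+c_8x)=(c_5+c_6x)(c_3+c_4x)$. This is an equation of degree exactly three
with at least four roots, a contradiction.
\end{proof}

\begin{lemma}\label{lem:values}
Suppose that $H_1(M;\Z)$ is finite and that $\alpha$ has order at least $6$.
\begin{enumerate}[{\rm (i)}]
\item In system {\rm (a)}, if $i,j,l$ are distinct, then $\alpha$ takes at least four values on $\Gamma_{il}$ or on
$\Gamma_{jl}$.
\item In system {\rm (b)}, if $T$ has one vertex, then $\alpha$ takes at least four values on $\Gamma_{12}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda_s\subset\Z^s$ be the lattice of vectors with coordinate sum zero. It has rank $s-1$ and covolume $\sqrt s$.

(i) Suppose that $\alpha$ takes $s\leq3$ values on $\Gamma_{il}$ and $s'\leq3$ values on $\Gamma_{jl}$. Direct the edges
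of types $il$ and $jl$ towards $v_l$. Label them by basis vectors $e_\mu\in\Z^s$ and $e'_\nu\in\Z^{s'}$ respectively,
according to their values. Each triangle $v_iv_jv_l$ then gives a label $e_\mu-e'_\nu$ to its third edge. Let
$\Lambda'\subseteq\Lambda=\Lambda_s\oplus\Lambda_{s'}$ be generated by the differences of labels given to the same edge.

Modulo $\Lambda'$, the labels form a cocycle on the subcomplex spanned by $v_i,v_j,v_l$. This subcomplex is a spine of
$M$ minus a ball. So we obtain a homomorphism $H_1(M;\Z)\to\Lambda/\Lambda'$, and $\alpha$ factors through it. It is
onto, since any two edges of the same type form a loop. Hence $\Lambda/\Lambda'$ is finite. The generators of
$\Lambda'$ have length at most $2$, so Hadamard's inequality gives
$$|\Lambda/\Lambda'|\leq2^{s+s'-2}/\sqrt{ss'}\leq16/3<6 .$$
This contradicts the order of $\alpha$.

(ii) Suppose that $\alpha$ takes $s\leq3$ values. Label the vertices of $P$ by basis vectors of $\Z^s$ according to
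their values. Label each directed edge of $P$ by the difference of the labels of its ends. Let
$\Lambda'\subseteq\Lambda_s$ be generated by the differences of labels of edges identified in $T$. Again we get a
homomorphism $H_1(M;\Z)\to\Lambda_s/\Lambda'$ through which $\alpha$ factors. It is onto, since every edge of $T$ is a
loop and the 1-skeleton of $P$ is connected. The generators of $\Lambda'$ have length at most $\sqrt8$. So the quotient
has order at most $8^{(s-1)/2}/\sqrt s<6$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:refined}
Let $M$ be a lens space and $k\in\{3,4\}$. Suppose that $\alpha_1=\alpha_2=\alpha_3=\alpha$ has order at least $6$, and
that every $\chi_A$ is nontrivial.
\begin{enumerate}[{\rm (i)}]
\item If $k=4$, then $\Psi(M)\geq|\Delta_4|+16$.
\item If $k=3$, then every one-vertex triangulation of $M$ has at least $\frac12(|\Delta_3|+1)$ tetrahedra.
\end{enumerate}
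\end{lemma}

\begin{proof}
(i) Use system (a). Here $b_0(W)=0$ and every $h_A$ equals $1$. By \eqref{eq:sig} and \eqref{eq:rW}, it suffices to
show that $b_1(W)=0$. The boundary is acyclic, so $H_1(W;\LL_\chi)=H_1(W,\partial W;\LL_\chi)$.

Let $\varphi$ be a linear functional on the span of the 1-handles which vanishes on the boundaries of the 2-handles.
We must show that $\varphi=0$. Regard the 1-handles as the edges of the 4-cube whose vertices are the sets $A$. The
values of $\varphi$ on a square with directions $i,j$ give a linear relation among the functions \eqref{eq:bdry} on
$\Gamma_{ij}$.

By Lemma \ref{lem:values}(i), after renumbering $1,2,3$, we may assume that $\alpha$ takes at least four values on both
$\Gamma_{12}$ and $\Gamma_{13}$. Consider either of the two 3-cubes with directions $1,2,3$. By Lemma \ref{lem:indep},
$\varphi$ vanishes on one of its two squares with directions $1,2$. The same lemma shows that, if $\varphi$ vanishes on
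one edge of a square with directions $1,2$ or $1,3$, then it vanishes on the whole square. Hence $\varphi$ vanishes on
both squares with directions $1,3$, and then on the entire 3-cube.

On a square with directions $1,4$, what remains is a relation between two functions whose ratio is $\alpha$. Since
$\alpha$ is not constant on $\Gamma_{14}$, we get $\varphi=0$.

(ii) By \eqref{eq:bdry} and Lemmas \ref{lem:indep} and \ref{lem:values}(ii), $R(\chi)+R(\chi\alpha)\geq7$. So
\eqref{eq:R} gives $|\Delta_3|\leq2t-1$.
\end{proof}

\section{Two estimates for lens spaces}

In this section $n\geq2$, $S=S(p,q)$ and $k\in\{3,4\}$. Characters are written additively, as elements of $U$. We
choose them so that each coordinate $u_i$ alternates between values near $0$ and values near $\frac12$.

For $A\subseteq\{1,\dots,k\}$, call an index $i$ {\em low} if $i+|A|$ is odd, and {\em high} otherwise. Let
$z(A)\in\R^n$ have entries $0$ at low indices and $\frac12$ at high indices. Put $d_1=d_n=1$, and $d_i=2$ for $1<i<n$.
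Modulo $1$, the number $(Dz(A))_i$ is $d_i/2$ if $i$ is low and $a_i/2$ if $i$ is high.

Call $i$ {\em defective} if $a_i+d_i$ is odd. For such an $i$, choose a sign $\varepsilon_i$, and let $E_i$ be whichever
of $\emptyset$ and $\{1,2,3\}$ satisfies $|E_i|\equiv d_i+i+1\pmod2$. Define $w(A)\in\R^n$ by
$$
w_i(A)=\begin{cases}
\varepsilon_i\,\big(|A\mathbin{\triangle}E_i|-2\big)/2&\mbox{if $i$ is defective},\\
\{d_i/2\}&\mbox{otherwise}.
\end{cases}
$$
Then $w(A)\equiv Dz(A)\pmod{\Z^n}$, and $w(A)$ is an affine function of the indicator vector of $A$. Also
$|w_i(A)|\leq1$. Counting with the binomial coefficients $1,3,3,1$ or $1,4,6,4,1$ gives, for each $i$,
\begin{equation}\label{eq:w}
\sum_Aw_i(A)^2\leq2^{k-2},\qquad\sum_{A:\ i\ {\rm low}}|w_i(A)|\leq2^{k-2}.
\end{equation}

Since $x\cdot Dx=\sum_ia_ix_i^2$, the map $D$ is invertible. Put
$$x(A)=D^{-1}w(A),\qquad u(A)=z(A)+x(A)\in U .$$
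Then $u(A)=\chi_A$, where $\chi=u(\emptyset)$ and $\alpha_l=u(\{l\})-u(\emptyset)$. Moreover,
\begin{equation}\label{eq:alpha}
\alpha_1=\alpha_2=\alpha_3=\big(\tfrac12,\dots,\tfrac12\big)+\tfrac12\sum_{i\ {\rm defective}}\pm D^{-1}e_i ,
\end{equation}
and the signs can be prescribed by the choice of the $\varepsilon_i$.

\begin{lemma}\label{lem:general}
For these characters, $|\Delta_k|\geq2^{k-2}(S-16n-4)$.
\end{lemma}

\begin{proof}
Fix $A$ and omit it from the notation. The sign $(-1)^{|A|+i-1}$ is $+1$ for low $i$ and $-1$ for high $i$. We have
$B(u_i)\geq-|x_i|$ for low $i$, and $-B(u_i)\geq\frac14-x_i^2$ for high $i$. For $i\geq2$ we have
$|\kappa(u_{i-1},u_i)|\leq2|x_j|$, where $j$ is the high one of $i-1$ and $i$. Also $|\kappa(u_0,u_1)|\leq1$. So Lemma
\ref{lem:formula} gives
$$
(-1)^{|A|}\big(\rho(u)-C\big)\geq\sum_{\rm high}\frac{a_i}{2}-2\sum_{\rm high}a_ix_i^2-2\sum_{\rm low}a_i|x_i|
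-4\sum_{\rm high}|x_i|-1 .
$$
From $\|x\|^2\leq\sum a_ix_i^2=x\cdot w$ we get $\|x\|\leq\|w\|$ and $\sum a_ix_i^2\leq\|w\|^2$. Also
$a_i|x_i|\leq|w_i|+|x_{i-1}|+|x_{i+1}|$. Hence the subtracted terms total at most
$$2\|w\|^2+2\sum_{\rm low}|w_i|+8\sum_{\rm high}|x_i|+1 .$$
By \eqref{eq:w} and the Cauchy--Schwarz inequality, the mean of this expression over $A$ is at most
$$\frac n2+\frac n2+8\sqrt{\frac n2\cdot\frac n4}+1\leq4n+1 .$$
Each index is high for half of the sets $A$. Summing over $A$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:exact}
Under the hypotheses of Theorem {\rm\ref{T3}(ii)}, every $\chi_A$ is nontrivial and $|\Delta_k|\geq2^{k-2}(S-4)$. The
signs $\varepsilon_i$ can be chosen so that $\alpha_1$ has order at least $6$.
\end{lemma}

\begin{proof}
No index $1<i<n$ is defective, so $w_i=0$ for these $i$. Put $p_{-1}=0$, $p_0=1$ and $p_i=a_ip_{i-1}+p_{i-2}$, so that
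$p_n=p$. Direct substitution shows that
\begin{equation}\label{eq:inv}
(D^{-1}e_1)_i=(-1)^{i-1}q_i/p,\qquad(D^{-1}e_n)_i=p_{i-1}/p .
\end{equation}
Hence $|x_i|\leq(q_i+p_{i-1})/p$. For $1<i<n$, we have $q_i\leq q_2\leq p/(a_1a_2+1)\leq p/7$, and likewise
$p_{i-1}\leq p/7$. For $i=1$, the inequalities $q\geq3$ and $p\geq3q+1$ give $q+1<p/2$. The case $i=n$ is symmetric.
Thus $|x_i|<\frac12$ for all $i$.

If $1$ is high, it follows that $u_1\notin\Z$. If $1$ is low, then $w_1=\pm\frac12$ and $px_1=qw_1+w_n\neq0$, so again
$u_1\notin\Z$. So every $\chi_A$ is nontrivial.

Put $\theta_i=0$ for high $i$. For low $i$, choose $\theta_i=\pm\frac12$ with $\theta_ix_i\geq0$. Then $y=x-\theta$ lies
in $[-\frac12,\frac12]^n$ and $y_i\equiv u_i-\frac12\pmod1$. Consider the symmetric bilinear form
$$\langle y,y'\rangle=\sum_i(-1)^{i-1}y_i(Dy')_i .$$
Lemma \ref{lem:formula} gives $\rho(u)=C'+2\langle y,y\rangle$ with $C'$ independent of $A$. This is immediate if no
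$u_i$ with $1\le i\le n$ is an integer. If $u_i\in\Z$, then $1<i<n$ and $u_{i-1}\equiv u_{i+1}\not\equiv0$, because $u$
is nontrivial. The two mixed terms containing $y_i$ then cancel, so the formula still holds.

Low indices are never adjacent. Expanding $\langle x-\theta,x-\theta\rangle$ therefore gives
$$
(-1)^{|A|}\big(\rho(u)-C'-2\langle x,x\rangle\big)=\sum_{\rm low}\Big(\frac{a_i}{2}-4\theta_iw_i\Big)
\geq\sum_{\rm low}\Big(\frac{a_i}{2}-2|w_i|\Big).
$$
The quantity $\langle x,x\rangle$ is a polynomial of degree at most two in the indicator vector of $A$. Since $k\geq3$,
its alternating sum is zero. Only $w_1$ and $w_n$ can be nonzero, so \eqref{eq:w} yields
$|\Delta_k|\geq2^{k-2}S-4\cdot2^{k-2}$.

Finally, an end index is defective exactly when its partial quotient is even. By \eqref{eq:inv}, both $D^{-1}e_1$ and
$D^{-1}e_n$ generate $U$. If just one end is defective, then \eqref{eq:alpha} shows that $2\alpha_1$ has order
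$p\geq13$. If both are defective, the two values of $\alpha_1$ obtained by changing $\varepsilon_n$ differ by a
generator. If both had order at most $5$, then $p$ would divide $12$, $15$ or $20$. But here $a_1,a_n\geq4$ are even,
so $p=17$ or $p>20$.
\end{proof}

\section{Proofs of Theorems \ref{T3}, \ref{T4} and Corollaries \ref{C1}, \ref{C2}}

\noindent {\em Proof of Theorem} \ref{T3}. By \eqref{eq:upper}, only the lower bounds are needed.

(i) Take all the $\alpha_l$ equal to $\alpha=\chi^{(\lfloor p/2\rfloor)}$, and take $\chi=\alpha^{-1}$. Then
$\chi_A=\alpha^{|A|-1}$.

If $p$ is even, then $\chi_A$ is trivial for odd $|A|$ and equals $\alpha$ for even $|A|$. By \eqref{eq:lp1},
$\rho(\alpha)=p/2-1$. So $\Delta_4=4p-8$ and $\Delta_3=2p-4$. Theorem \ref{T1} gives
$\Psi(L(p,1))\geq2+(4p-8)+7-1=4p$, and Theorem \ref{T2} gives $c(L(p,1))\geq p-3$.

If $p\geq5$ is odd, then $\chi_A$ is trivial exactly when $|A|=1$. By \eqref{eq:lp1},
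$$
\rho(\alpha^{\pm1})=\frac{p^2-1}{2p}-1,\qquad\rho(\alpha^2)=1-\frac2p,\qquad\rho(\alpha^3)=\frac{p^2-9}{2p}-1 .
$$
Hence
$$
\Delta_4=7\rho(\alpha)-4\rho(\alpha^2)+\rho(\alpha^3)=4p-12,\qquad\Delta_3=4\rho(\alpha)-\rho(\alpha^2)=2p-5 .
$$
Theorem \ref{T1} gives $\Psi(L(p,1))\geq2+(4p-12)+11-1=4p$. Theorem \ref{T2} gives $c(L(p,1))\geq p-\frac72$, and so
$c(L(p,1))\geq p-3$.

(ii) Lemmas \ref{lem:exact} and \ref{lem:refined}(i) give $\Psi(L(p,q))\geq4(S-4)+16=4S$. A minimal triangulation of a
lens space with $p\geq4$ has one vertex \cite[Theorem 6.1]{jr03}. So Lemmas \ref{lem:exact} and
\ref{lem:refined}(ii) give $c(L(p,q))\geq S-\frac72$, and hence $c(L(p,q))\geq S-3$. \hfill$\Box$

\bigskip

\noindent {\em Proof of Corollary} \ref{C1}. We have $(kq+1)/q=[k,q]$. If $k$ and $q$ are both odd, the statement is
Swartz's theorem \cite{sw}. Otherwise it is a case of Theorem \ref{T3}(ii). \hfill$\Box$

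\bigskip

\noindent {\em Proof of Theorem} \ref{T4}. For $n=1$ this follows from Theorem \ref{T3}(i). For $n\geq2$, apply Lemma
\ref{lem:general} with $k=4$ in the last assertion of Theorem \ref{T1}, and with $k=3$ in Theorem \ref{T2}.
\hfill$\Box$

\bigskip

\noindent {\em Proof of Corollary} \ref{C2}. By \cite[Theorem 1]{abh}, the inequality
$S(p,q)\geq\frac{6}{\pi^2}\log p\log\log p$ holds for all but a proportion $O(1/\log\log p)$ of the $q$ coprime to $p$.
For every $q$ we have $n=O(\log p)$. The corollary follows from Theorem \ref{T4} and \eqref{eq:upper}. \hfill$\Box$

\end{document}
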